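\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem*{phys}{Physical interpretation}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\A}{\mathfrak A}
\newcommand{\Hi}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\St}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\title{Feynman checkers with interaction:\\ the continuum limit in real time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We let Feynman checkers interact by assigning a phase to each meeting of two checkers. This gives the unitary six-vertex model proposed by Destri and de Vega as a real-time lattice version of the massive Thirring model. We prove that, after mass renormalization, it has a continuum limit satisfying the Wightman axioms, for every value of the coupling. The limiting field has a mass gap, has an explicit anomalous dimension, and is not a generalized free field. The only input from the Bethe ansatz is the ground state energy of the XXZ chain.
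\end{abstract}

\section{Introduction}

Skopenkov and Ustinov \cite{SU} turned Feynman checkers into a real-time lattice theory of free electrons and positrons. They introduced a contact four-fermion interaction and observed that it needs renormalization. They posed the challenge of finding an interacting model whose continuum limit satisfies the Wightman axioms.

We meet this challenge for the simplest four-fermion interaction, the Thirring one, which involves a single species of checkers (see Definitions~\ref{d1}--\ref{d3}). The continuum limit exists along the whole family of lattice steps and for all couplings (see Theorem~\ref{t1}). It is massive, depends on the coupling, and is non-Gaussian (see Theorems~\ref{t2}--\ref{t4}). Our result concerns a neutral field. We neither construct the charged fields nor compute the scattering matrix, and we do not treat the two-species Fermi model of \cite{SU}.

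\subsection{Background}

The model and its scaling are due to Destri and de Vega \cite{DV}. They argued by the Bethe ansatz that it describes the massive Thirring model, equivalently the sine-Gordon model with $\beta^2=8(\pi-\gamma)$, where $\gamma\in(0,\pi)$ is the coupling. A close relative is the Thirring quantum cellular automaton, whose two-particle sector is solved in \cite{BDPT}. To our knowledge, convergence of these models to a quantum field theory has not been proved away from the free point $\gamma=\pi/2$.

The constructions of such fields by functional integrals use imaginary time. Benfatto, Falco, and Mastropietro \cite{BFM} constructed the massive Thirring model at small coupling. Bauerschmidt and Webb \cite{BW} constructed the sine-Gordon model on the plane at $\beta^2=4\pi$, and Bhattacharya \cite{Bh} treats the endpoint $\beta^2=8\pi$. See \cite{Vi} for an account of the remaining range, and \cite{Le} for an algebraic approach which starts from the scattering matrix. For the six-vertex model with \emph{positive} weights, convergence to the massless Gaussian free field is proved in \cite{DKLM,OAI}. We use none of these results.

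Our proof shows that the continuum theory already acts on the Hilbert space of the infinite XXZ chain. There the transfer matrix is a finite Blaschke product in the spectral parameter. The zeros of this product play the role of particles and determine an energy and a momentum. The modular group of the half-chain shifts the zeros and plays the role of Lorentz boosts. A suitable boost then makes the lattice dynamics converge strongly.

Several ideas come from earlier work. The description of excitations by zeros of eigenvalues is standard in the Bethe ansatz literature; cf.~\cite{FT}. Lattice boosts go back to Baxter's corner transfer matrix \cite{Ba,Th}, and their similarity to modular groups is noted in \cite{Ni}. Lemma~\ref{l1} is an operator norm version of the inversion relation used in \cite{IMP}. The first part of Proposition~\ref{p4} is an application of a theorem of Borchers \cite{Bo}, and we follow Florig's proof \cite{Fl}. Inner functions appear as endomorphisms of half-line algebras in the work of Longo and Witten \cite{LW}. The proof of Theorem~\ref{t4} adapts arguments of Jost--Schroer and Greenberg \cite{SW,Gr}.

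\subsection{Organization of the paper}

Section~\ref{s2} contains the definitions, the results, and open problems. Section~\ref{s3} contains the proofs. Remarks and physical interpretations are informal, and no proof depends on them.

\section{Interacting checkers: statements}\label{s2}

\subsection{Construction outline}

The model is obtained from Feynman's one in four steps.
\begin{description}
\item[Step 1:] many checkers move at once, and each meeting contributes a phase;
\item[Step 2:] the weight of a turn becomes a coupling-dependent power of the lattice step;
\item[Step 3:] the Dirac sea is prescribed on a light ray, as a ground state of the XXZ chain;
\item[Step 4:] the observable is the net number of turns at a vertex.
\end{description}
Step 3 replaces the small imaginary mass used in \cite{SU} to select the vacuum.

\subsection{Definition of the model}

We use the light-cone coordinates $y=(y_1,y_2)$, so that $x=y_2-y_1$ and $t=y_1+y_2$.

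\begin{definition}\label{d1}
Fix the \emph{coupling} $\gamma\in(0,\pi)$. For $z\in\mathbb C$ put
\[
v:=-\frac{iz}{\pi},\qquad [v]:=\frac{\sin\gamma v}{\sin\gamma},\qquad
\mathsf b:=\frac{[v]}{[1-v]},\qquad \mathsf c:=\frac1{[1-v]}.
\]
Let $R(z)$ be the operator on $\mathbb C^2\otimes\mathbb C^2$ which fixes $|00\rangle$ and $|11\rangle$ and sends
\[
|10\rangle\mapsto\mathsf b|10\rangle+\mathsf c|01\rangle,\qquad
|01\rangle\mapsto\mathsf b|01\rangle+\mathsf c|10\rangle .
\]
It is unitary for real $z$. For a \emph{lattice step} $\eps\in(0,2)$ put $\Theta:=2\log(2/\eps)$.

The \emph{vertex} $(i,j)\in\mathbb Z^2$ is the point $y=(i\eps,j\eps)$. It is the crossing of the $i$-th right-moving line with the $j$-th left-moving line. Each edge carries $0$ or $1$ checkers. The weight of a vertex is the entry of $R(\Theta)$ between the incoming and the outgoing occupation numbers of the two lines.
\end{definition}

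\begin{phys}
For $z=\Theta$, going straight and turning have the weights
\[
\mathsf b=\frac{-e^{i\psi}}{\sqrt{1+\mu^2}},\quad \mathsf c=i\mu\,\mathsf b,\quad\text{where}\quad
\mu=\frac{\sin\gamma}{\sinh(\gamma\Theta/\pi)},\quad \cos\psi=\frac{\cos\gamma}{\sqrt{1+\mu^2}},\quad 0<\psi<\pi.
\]
The factor $-e^{i\psi}$ per step and the sign of $\mu$ can be absorbed into the basis vectors. Then a lone checker has Feynman's weights with the bare mass $\mu/\eps$. Two checkers meeting at a vertex get the exchange sign $-1$ times the interaction phase $e^{i(\pi-2\psi)}$. This phase tends to $e^{i(\pi-2\gamma)}$ as $\eps\to0$, so $\gamma=\pi/2$ is the free model. The relation $\mu\sim2\sin\gamma\,(\eps/2)^{2\gamma/\pi}$ is the mass renormalization.
\end{phys}

\begin{definition}\label{d2}
Assign a copy of $\mathbb C^2$, called the \emph{site} $j$, to the $j$-th left-moving line. Let $n_j=|1\rangle\langle1|$ and $\sigma_j^\pm$ be its occupation number and its raising and lowering operators. An operator is \emph{local} if it acts on finitely many sites. Let $\A$ be the norm closure of the local operators. Let $\A^0$ be the subalgebra of \emph{neutral} ones, that is, those fixed by the gauge transformations $\sigma_j^\pm\mapsto e^{\pm is}\sigma_j^\pm$.

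Assign one more copy $\mathsf a$ of $\mathbb C^2$ to a right-moving line. For local $A$ put
\begin{equation}\label{alpha}
W_{k,l}(z):=R_{\mathsf a,l}(z)\cdots R_{\mathsf a,k+1}(z)R_{\mathsf a,k}(z),\qquad
\alpha_z(A):=\lim_{k\to-\infty,\ l\to+\infty}W_{k,l}(z)^{-1}A\,W_{k,l}(z).
\end{equation}
\end{definition}

The entries of $W_{k,l}(\Theta)$ are the sums over configurations of checkers along one right-moving line. Thus $\alpha_\Theta$ is the Heisenberg evolution from one light ray to the next.

\begin{proposition}[The evolution is well-defined]\label{p1}
For real $\lambda$, the limit $\alpha_\lambda(A)$ exists in norm and acts trivially on $\mathsf a$. The maps $\alpha_\lambda$ extend to commuting automorphisms of $\A$ preserving $\A^0$. The map $\alpha_0$ is the shift $j\mapsto j-1$.
\end{proposition}

\begin{definition}\label{d3}
Put $h_j:=-\sigma_j^+\sigma_{j+1}^--\sigma_j^-\sigma_{j+1}^+-\cos\gamma\,(n_j-n_{j+1})^2$. Consider the states $\omega$ on $\A$ invariant under the shift and the gauge transformations. Those minimizing $\omega(h_0)$ form a nonempty compact convex set. A \emph{Dirac sea} is any extreme point of this set.

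For real $f\in C_c^\infty(\mathbb R^2)$ define the \emph{lattice field}
\[
Y_\eps(f):=\sum_{i,j}f(i\eps,j\eps)\,Y_{i,j},\qquad Y_{i,j}:=\alpha_\Theta^{i+1}(n_j)-\alpha_\Theta^{i}(n_j).
\]
\end{definition}

\begin{phys}
The operator $Y_{i,j}$ counts the checkers turning left at the vertex $(i,j)$ minus those turning right. It is the lattice divergence of the axial current, a renormalized version of the pseudoscalar density of the Dirac field.
\end{phys}

\subsection{The continuum limit}

Recall the Wightman axioms for a Hermitian scalar field $\Phi$ \cite{SW}. The connected Poincar\'e group acts unitarily on a Hilbert space, with spectrum in the forward cone and a unique invariant state $\Omega$. The field is a covariant symmetric operator-valued tempered distribution on an invariant dense domain. It commutes with itself at spacelike separation, and $\Omega$ is cyclic for it.

In the following theorems $\gamma\in(0,\pi)$ and the Dirac sea $\omega$ are arbitrary.

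\begin{theorem}[Continuum limit]\label{t1}
There is a Hermitian scalar Wightman field $\Phi$ on $\mathbb R^2$, essentially self-adjoint for real test functions, with the following property. For all real $f_1,\dots,f_n\in C_c^\infty(\mathbb R^2)$ and all bounded continuous $u_1,\dots,u_n\colon\mathbb R\to\mathbb C$,
\[
\lim_{\eps\searrow0}\omega\bigl(u_1(Y_\eps(f_1))\cdots u_n(Y_\eps(f_n))\bigr)
=\bigl\langle\Omega,\,u_1(\Phi(f_1))\cdots u_n(\Phi(f_n))\,\Omega\bigr\rangle .
\]
Moreover, $\omega(Y_\eps(f_1)Y_\eps(f_2))\to\langle\Omega,\Phi(f_1)\Phi(f_2)\Omega\rangle$.
\end{theorem}

There is no restriction on the supports or on the time order of the test functions. Denote
\[
\delta:=\frac\pi2\min\Bigl\{1,\frac{\pi-\gamma}{\gamma}\Bigr\},\qquad m_0:=2\sin\delta,\qquad
\hat f(p_+,p_-):=\int f(y)\,e^{i(p_+y_1+p_-y_2)}\,dy .
\]

\begin{theorem}[Mass gap]\label{t2}
The mass operator is at least $m_0$ on the orthogonal complement of $\Omega$.
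\end{theorem}

\begin{theorem}[Anomalous dimension]\label{t3}
There is a nonzero finite measure $\varrho$ on $[m_0,\infty)$ such that
\[
\|\Phi(f)\Omega\|^2=\int M^4\,d\varrho(M)\int_{\mathbb R}|\hat f(Me^\theta,Me^{-\theta})|^2\,d\theta .
\]
The moment $\int M^p\,d\varrho(M)$ is finite if and only if $p<4\gamma/\pi$.
\end{theorem}

In particular, different couplings give different fields, even up to rescaling.

\begin{theorem}[Non-Gaussianity]\label{t4}
The field $\Phi$ is not a generalized free field: some truncated Wightman function of order greater than $2$ is nonzero.
\end{theorem}

\begin{phys}
These values agree with the predictions for the sine-Gordon model with solitons of mass $1$. For $\gamma\le\pi/2$ the number $m_0=2$ is the two-soliton threshold, and for $\gamma>\pi/2$ it is the mass of the lightest breather. Theorem~\ref{t3} says that $\Phi$ has the short-distance dimension $2-2\gamma/\pi=\beta^2/4\pi$, which is that of $\sin\beta\varphi$. The free Dirac value is $1$.
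\end{phys}

\begin{remark}
The occupation numbers themselves also feel massless modes at the bottom of the sea; cf.~\cite{GS}. These modes propagate along the lines without turning and drop out of $Y_\eps$.
\end{remark}

\subsection{Open problems}

\begin{problem}
Prove that the Dirac sea is unique, and that the moments of $Y_\eps$ of order greater than $2$ converge as well.
\end{problem}

\begin{problem}
Construct the charged fields, compute the scattering matrix, and identify $\Phi$ with the field of \cite{BFM} at small coupling.
\end{problem}

\section{Proofs}\label{s3}

The subsections depend on each other as follows:
\[
\S\ref{ss1}\to\S\ref{ss2}\to\S\ref{ss3}\to\S\ref{ss4}\to\S\ref{ss5}\to\S\ref{ss6},\ \S\ref{ss7}.
\]
The letters $\lambda,\theta,s$ denote real numbers. Positive constants $c,C$ may depend on $\gamma$, on $\omega$, and on fixed test functions, exponents, and local operators. Inner products are antilinear in the first argument. Put $\St:=\{z:0\le\im z\le\pi\}$ and $\varkappa:=\gamma/(\pi\sin\gamma)$.

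We use two facts from the exact solution. First, the transfer matrices $\tr_{\mathsf a}W_{k,l}(z)$ commute for different $z$ \cite[Ch.~9]{Ba}. Second, the ground state energy per site of $\sum h_j$ on a long ring tends to
\begin{equation}\label{YY}
e_0:=-\sin\gamma\int_{-\infty}^\infty\frac{\sinh(\pi-\gamma)x}{\sinh\pi x\,\cosh\gamma x}\,dx<0 .
\end{equation}
This is the formula of Yang and Yang \cite{YY}; the condensation of Bethe roots behind it is proved in \cite{Ko,DKKMT}. Taking a limit of ground states of rings, we get $\omega(h_0)\le e_0$ for each Dirac sea.

\subsection{The evolution (Proposition~\ref{p1})}\label{ss1}

The operator $R(0)$ swaps the two factors, and $R(z)^{-1}=R(-z)=R(\bar z)^*$. Let $X^+,X^3,X^-$ be the raising, diagonal Pauli, and lowering matrices on $\mathsf a$. Each operator is uniquely of the form $1\otimes Z+\sum_\nu X^\nu\otimes Z_\nu$; call the latter sum its \emph{memory part}. Let $F_n(z)$ be the $3\times3$ matrix with operator entries which sends $X^\nu$ to the memory part of $W_{1,n}(z)^{-1}X^\nu W_{1,n}(z)$.

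\begin{lemma}[Loss of memory]\label{l1}
For $|\im z|\le\delta$ we have $\|F_n(z)\|\le Cn\,|\tanh(\pi z/4\delta)|^n$.
\end{lemma}

\begin{proof}
Direct multiplication gives $F_1=\frac{[v]}{[1-v][1+v]}L$, where
\begin{align*}
L\colon\quad X^\pm&\mapsto X^\pm\otimes[v\pm\sigma^3]\pm\cos\gamma\,X^3\otimes\sigma^\pm,\\
X^3&\mapsto-[v]\,X^3\otimes1-2X^+\otimes\sigma^-+2X^-\otimes\sigma^+ .
\end{align*}
The matrix $F_n$ is a product of $n$ copies of $F_1$ acting on the same $\mathbb C^3$ and on different sites. Hence it is bounded and analytic in the strip $|\im z|\le\delta$, and it has a zero of order at least $n$ at $z=0$.

As an operator on $\mathbb C^3\otimes\mathbb C^2$, the matrix $L$ splits into two $1\times1$ blocks $[v+1]$ and the two blocks
\[
\begin{pmatrix}[v-1]&\mp2\\ \pm\cos\gamma&-[v]\end{pmatrix}.
\]
Consider the line $\im z=\delta$ if $\gamma\le\pi/2$, and the line $\im z=-\delta$ otherwise. On this line $[v-1]=-\overline{[v]}$ in the former case and $[v-1]=\overline{[v]}$ in the latter. In both cases $|[v]|^2+2|\cos\gamma|=|[v+1]|^2$.

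For $\gamma\ne\pi/2$, rescale $X^3$ so that the off-diagonal entries have modulus $\sqrt{2|\cos\gamma|}$. Then $F_1$ is unitary on the line, and $\|F_n\|\le C$ there. For $\gamma=\pi/2$, the matrix $F_1$ is block triangular with unitary diagonal blocks and bounded entries, and $\|F_n\|\le Cn$. The same bounds hold on the opposite line, by taking adjoints and using $R(\bar z)^*=R(z)^{-1}$. Since $|\tanh(\pi z/4\delta)|=1$ on both lines, the maximum principle gives the lemma.
\end{proof}

Define the function
\[
K(v):=\exp\int_{-\infty}^\infty\frac{\sinh((\pi-\gamma)x)\,\sinh(2\gamma vx)}{2x\,\sinh\pi x\,\cosh\gamma x}\,dx,\qquad|\re v|<1 .
\]
Then $K(-v)=1/K(v)$ and $K'(0)=-\pi\varkappa e_0$. The table integral
\[
\int_{-\infty}^\infty\frac{\sinh ax\,\sinh bx}{x\sinh\pi x}\,dx=\log\frac{\cos\frac{a-b}2}{\cos\frac{a+b}2}
\]
gives $[1-v]K(v)=[v]K(1-v)$.

Close the sites $-N/2<j\le N/2$ into a ring, with $N$ even, and let $H_N$ be the sum of the $h_j$ along the ring. Put $T(z):=K(v)^{-N}\tr_{\mathsf a}W_{1-N/2,\,N/2}(z)$.

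\begin{lemma}\label{l2}
The matrices $T(z)$ extend analytically to a neighbourhood of $\St$. On $\St$ they commute and satisfy $T(z)^*=T(\bar z+i\pi)$ and $\|T(z)\|\le2$. The matrix $T(0)$ is the rotation of the ring, and $T'(0)=i\varkappa\,T(0)(H_N-Ne_0)$. As $N\to\infty$, we have $\|T(\bar z)^*T(z)-1\|\to0$ locally uniformly in $|\im z|<\delta$.
\end{lemma}

\begin{proof}
Multiply the weights $1,\mathsf b,\mathsf c$ by $[1-v]$. They become the entire functions $[1-v],[v],1$, and the normalization becomes $([1-v]K(v))^{-N}$. The function $[1-v]K(v)$ is invariant under $v\mapsto1-v$, so it is analytic and nonzero near $\St$. The same substitution exchanges the first two weights. This amounts to transposition at each site and conjugation by the spin flip of $\mathsf a$, which gives the formula for $T(z)^*$.

On the real line $T$ is a phase times the trace of a unitary over $\mathbb C^2$. So $\|T\|\le2$ on both boundary lines. Since $T$ grows at most exponentially, the Phragm\'en--Lindel\"of principle extends the bound to $\St$.

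The formula for $T'(0)$ follows from $R(z)=R(0)(1+i\varkappa z\,h+O(z^2))$, where $h$ is the two-site operator of Definition~\ref{d3}. Finally, $T(\bar z)^*T(z)=\tr_{\mathsf a}W^{-1}\cdot\tr_{\mathsf a}W$ is the trace of the $4\times4$ matrix of the map $X\mapsto W^{-1}XW$. This map fixes $1$, so the trace equals $1+\tr F_N(z)$. Apply Lemma~\ref{l1}.
\end{proof}

Denote by $\A_{\le0}$ and $\A_{>0}$ the algebras of the two half-chains.

\begin{proof}[Proof of Proposition~\ref{p1}]
The factors of $W$ to the right of the support of $A$ cancel in \eqref{alpha}. After $n$ factors to the left of the support, the memory part is $O(\|F_n\|)$, and so is the change made by the next factor. By Lemma~\ref{l1} the limit exists locally uniformly in $|\im z|<\delta$ and has no memory part. The same holds for $\alpha'_z(A):=\lim WAW^{-1}$, with left and right interchanged.

Taking the trace over $\mathsf a$ of $AW=W(W^{-1}AW)$ and of $WA=(WAW^{-1})W$, we get
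\begin{equation}\label{ring}
A\,T(\lambda)=T(\lambda)\,\alpha_\lambda(A)+o(1),\qquad T(\lambda)A=\alpha'_\lambda(A)\,T(\lambda)+o(1)
\end{equation}
in norm as $N\to\infty$. Here the elements of $\A$ are replaced by their local approximations. By Lemma~\ref{l2} the matrices $T(\lambda)$ commute and are asymptotically unitary. Hence $\alpha'_\lambda=\alpha_\lambda^{-1}$, and the $\alpha_\lambda$ commute. The remaining assertions are immediate.
\end{proof}

The construction also shows that
\begin{equation}\label{half}
\alpha_\lambda(\A_{\le0})\subset\A_{\le0},\qquad\alpha_\lambda^{-1}(\A_{>0})\subset\A_{>0}.
\end{equation}
As $\lambda\to\pm\infty$, the weights $(\mathsf b,\mathsf c)$ tend to $(-e^{\pm i\gamma},0)$ with the error $O(e^{-\gamma|\lambda|/\pi})$. With the limiting weights, the product of the $R$'s over an interval is a function of $n_{\mathsf a}$ and of the number of checkers in the interval. It therefore commutes with the neutral operators on this interval. Thus
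\begin{equation}\label{infty}
\|\alpha_\lambda(A)-A\|\le Ce^{-\gamma|\lambda|/\pi}\qquad\text{for each local neutral }A.
\end{equation}

\subsection{Analytic continuation (Proposition~\ref{p2})}\label{ss2}

Let $\Hi$ be the GNS space of $\omega$ restricted to $\A^0$, with the cyclic vector $\Omega$. This restriction is an extreme shift-invariant state. So by \cite[Theorem~4.3.17]{BR},
\begin{equation}\label{erg}
\frac1r\sum_{j=1}^r\alpha_0^j(A)\Omega\to\omega(A)\Omega\qquad\text{as }r\to\infty,\text{ for each }A\in\A^0 .
\end{equation}

\begin{proposition}\label{p2}
There are commuting contractions $U(z)$ on $\Hi$, weakly continuous in $z\in\St$ and analytic inside $\St$, such that $U(z)^*=U(\bar z+i\pi)$. For real $\lambda$ the operator $U(\lambda)$ is unitary and $U(\lambda)A\Omega=\alpha_\lambda^{-1}(A)\Omega$. In particular, $\omega$ is invariant under all $\alpha_\lambda$.
\end{proposition}

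\begin{proof}
Let $D_N$ be the density matrix of $\omega$ on the $N$ sites, averaged over the rotations of the ring. Then $\tr D_NA\to\omega(A)$ for local $A$. By \eqref{YY} we have $\tr D_N(H_N-Ne_0)\le C$. The functions $w_N(z):=\tr D_NT(z)T(0)^{-1}$ are bounded by $2$. Pass to a subsequence converging to some $w$ in the weak-$*$ topology of $H^\infty(\St)$.

\textbf{Step 1: $w\not\equiv0$.} Take a common eigenvector of the normal matrices $T(z)$. Let $u(z)$ and $E$ be the corresponding eigenvalues of $T(z)T(0)^{-1}$ and $\varkappa(H_N-Ne_0)$. By Lemma~\ref{l2}, $u(z)\overline{u(\bar z)}=1+o(1)$ in the disc $|z|\le r:=\delta/2$, uniformly over the eigenvectors. So $u$ has no zeros in the disc, and
\[
\log u(z)=i\sum_{k\ge1}a_kz^k+o(1),\qquad a_k\in\mathbb R,\quad a_1=E.
\]
Since $|u|\le2$ in the upper half-disc, the function $g(\varphi):=1+\sum a_kr^k\sin k\varphi$ is nonnegative on $[0,\pi]$ for large $N$. Using $|\sin k\varphi|\le k\sin\varphi$, we get
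\[
|a_k|r^k\le\frac{2k}\pi\int_0^\pi(g+1)\sin\varphi\,d\varphi=k\Bigl(Er+\frac8\pi\Bigr).
\]
Hence $|u(z)-1|\le C|z|(Er+8/\pi)+o(1)$ for $z\in\St$ with $|z|\le r/2$. Averaging with $D_N$ gives $|w(z)-1|\le C|z|$ near $0$.

\textbf{Step 2: continuation after multiplication by $w$.} For local neutral $A,B$ define a function on $\partial\St$ by
\[
G_{A,B}(\lambda):=\omega(A^*\alpha_\lambda^{-1}(B)),\qquad G_{A,B}(\lambda+i\pi):=\omega(A^*\alpha_\lambda(B)).
\]
Let $Z_N$ be uniformly bounded matrices commuting with the rotation. Then
\[
\tr D_NXZ_N-\omega(X)\tr D_NZ_N\to0
\]
for each local neutral $X$. Indeed, $X$ can be replaced by an average of its shifts, and then we apply the Cauchy--Schwarz inequality and \eqref{erg}. Together with \eqref{ring} and its adjoint, this gives
\[
\tr D_NA^*T(z)B\,T(0)^{-1}=G_{A,B}(z)\,w_N(z)+o(1)\qquad\text{for }z\in\partial\St .
\]
The left side is analytic in $\St$. It is bounded by $2\|A\Omega\|\|B\Omega\|+o(1)$, because $D_N$ commutes with $T(0)$. Hence $wG_{A,B}$ is the boundary value of a function in $H^\infty(\St)$ of norm at most $2\|A\Omega\|\|B\Omega\|$.

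\textbf{Step 3: removing $w$ and the factor $2$.} Apply Step 2 to $A'=\prod_{l=1}^k\alpha_0^{j_l}(A)$ and $B'=\prod_{l=1}^k\alpha_0^{j_l}(B)$. Average over $(j_1,\dots,j_k)\in\{1,\dots,r\}^k$ and let $r\to\infty$. Distant operators asymptotically commute. So by \eqref{erg} the averages of $G_{A',B'}$, $\|A'\Omega\|^2$, and $\|B'\Omega\|^2$ tend to $G_{A,B}^k$, $\|A\Omega\|^{2k}$, and $\|B\Omega\|^{2k}$.

Thus $wG_{A,B}^k$ lies in $H^\infty(\St)$ and has norm at most $2(\|A\Omega\|\|B\Omega\|)^k$. By Step 1, the quotient $(wG_{A,B})/w$ is a meromorphic extension of $G_{A,B}$. Taking $k$-th roots and letting $k\to\infty$, we see that this extension is bounded by $\|A\Omega\|\|B\Omega\|$, hence analytic. It is continuous on $\St$ because its boundary values are continuous.

Define $U(z)$ by $\langle A\Omega,U(z)B\Omega\rangle=G_{A,B}(z)$. The contractions $U(\lambda)$ and $U(\lambda+i\pi)$ are inverse to each other, hence unitary. The remaining assertions hold on $\partial\St$ and extend to $\St$ by the Poisson formula.
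\end{proof}

\subsection{Energy and momentum (Proposition~\ref{p3})}\label{ss3}

By the spectral theorem, $\Hi$ is a direct integral in which $U(z)$ is multiplication by a number $\tau(z)$. Almost everywhere, $\tau$ is analytic inside $\St$, is bounded by $1$, and satisfies $\overline{\tau(z)}=\tau(\bar z+i\pi)$. We have $\tau\equiv1$ on $\mathbb C\Omega$. By \eqref{erg}, we have $\tau(0)\ne1$ almost everywhere on $\Omega^\perp$.

\begin{proposition}\label{p3}
Almost everywhere on $\Omega^\perp$,
\[
\tau(z)=\prod_{j=1}^d\frac{e^z-e^{z_j}}{e^z-e^{\bar z_j}},\qquad z_j=\theta_j+i\varphi_j,\qquad\delta\le\varphi_j\le\pi-\delta .
\]
The degree $d\ge2$ is finite and even, and the zeros are symmetric under $\varphi\mapsto\pi-\varphi$.
\end{proposition}

\begin{proof}
For local $A$ the vector $U(z)A\Omega=\alpha'_z(A)\Omega$ extends analytically to $|\im z|<\delta$. Hence almost every $\tau$ does so too, and $|\tau|=1$ on the real line. By reflection, $\tau$ has no zeros with $0\le\im z<\delta$. By symmetry the same holds near the upper boundary.

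So $\tau$ is an inner function of $e^z$, singular at most at $0$ and $\infty$. The canonical factorization gives, for some $a_\pm\ge0$,
\begin{equation}\label{q}
q(\lambda):=\frac{d}{d\lambda}\arg\tau(\lambda)=a_+e^\lambda+a_-e^{-\lambda}+\sum_j\frac{\sin\varphi_j}{\cosh(\lambda-\theta_j)-\cos\varphi_j}.
\end{equation}
The $j$-th term of the sum is comparable to $e^{-|\lambda-\theta_j|}$, and $|q'|\le Cq$. It follows that
\begin{equation}\label{unit}
\int_I|1-\tau(\lambda)|^2d\lambda\ge c\min\{1,\max_Iq^2\}\qquad\text{for each unit interval }I.
\end{equation}
By \eqref{infty}, the integral $\int_{\mathbb R}|1-\tau|^2d\lambda$ is finite almost everywhere. So $q\to0$ at $\pm\infty$. Hence $a_\pm=0$, there are finitely many zeros, and $\tau(\pm\infty)=1$. Finally, $\tau(-\infty)=\prod e^{2i\varphi_j}=(-1)^d$ by the symmetry of the zeros.
\end{proof}

Define self-adjoint operators, equal to zero on $\Omega$, by
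\[
P_\pm:=\sum_{j=1}^d\sin\varphi_j\,e^{\pm\theta_j},\qquad M:=\sqrt{P_+P_-}.
\]
Put $S(y):=e^{i(y_1P_++y_2P_-)}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{gap}
M\ge\sum\sin\varphi_j\ge m_0\qquad\text{on }\Omega^\perp .
\end{equation}
By \eqref{q}, for all real $\lambda$,
\begin{equation}\label{bounds}
q(\lambda)+|1-\tau(\lambda)|\le Ce^{\mp\lambda}P_\pm .
\end{equation}
Whenever $\eps$ and $\lambda$ appear together below, they are related by $\eps=2e^{-\lambda}$, that is, $\lambda=\Theta/2$. For each fixed $\tau$, as $\eps\to0$,
\begin{equation}\label{asym}
q(\pm\lambda)=\eps P_\pm+o(\eps),\qquad\tau(\pm\lambda)=1\mp i\eps P_\pm+o(\eps).
\end{equation}
Hence
\begin{equation}\label{strong}
U(\lambda)^{-i}U(-\lambda)^j\to S(y)\ \text{ strongly, as }\eps\to0\text{ and }(i\eps,j\eps)\to y.
\end{equation}

Let $Q$ be multiplication by $q(0)\ge0$. Differentiating $\alpha'_z(A)$ at $z=0$ gives $QA\Omega=\varkappa\sum_j[h_j,A]\Omega$ for local $A$. These vectors form a core for the generator of the XXZ dynamics \cite[Theorem~6.2.4]{BR}. So they form a core for $Q$, and they lie in the domains of all powers of $Q$.

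\subsection{Lorentz boosts (Proposition~\ref{p4})}\label{ss4}

Let $\M$ be the von Neumann algebra generated by the neutral part of $\A_{>0}$. The space $\overline{\M\Omega}$ is invariant under all $U(\lambda)$ by \eqref{half}. By analytic continuation it is invariant under $U(i\pi)=U(0)^{-1}$, so it equals $\Hi$. Likewise $\Omega$ is cyclic for the left half-chain, hence separating for $\M$.

Let $\Delta$ be the modular operator of $(\M,\Omega)$, and put $V_s:=\Delta^{-is/2\pi}$. Let $\mathcal K$ and $\mathcal K'$ be the closures of $\M_{sa}\Omega$ and $\M'_{sa}\Omega$. We use the following facts of the Tomita--Takesaki theory \cite[\S2.5]{BR}.
\begin{itemize}
\item The unitaries $V_s$ fix $\Omega$ and preserve $\M$, $\M'$, $\mathcal K$, and $\mathcal K'$. The inner products between $\mathcal K$ and $\mathcal K'$ are real.
\item For $\zeta\in\mathcal K$, the vector $V_z\zeta$ is bounded and continuous on $\St$, analytic inside, and lies in $\mathcal K'$ for $\im z=\pi$. The same holds with $\mathcal K,\mathcal K'$ interchanged and $\St$ replaced by $-\St$.
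\end{itemize}
We also use that a bounded analytic function in a strip, continuous up to the boundary and real there, is constant. This follows by reflection and Liouville's theorem.

The occupation number of the right-moving line just after the site $0$ is the projection
\[
N_\lambda:=\lim_{k\to-\infty}W_{k,0}(\lambda)^{-1}n_{\mathsf a}W_{k,0}(\lambda)\in\A_{\le0}\cap\A^0 .
\]
Thus $N_0=n_0$. Put $\xi_\lambda:=(N_\lambda-\omega(N_\lambda))\Omega$. We have $\xi_0\ne0$, since otherwise all the sites would be empty or all would be full, and $\omega(h_0)=0>e_0$.

Conservation of checkers at the site $0$ gives $n_0-\alpha_\lambda(n_0)=N_\lambda-\alpha_0(N_\lambda)$. Hence
\begin{equation}\label{eta}
\xi_\lambda=(1-\overline{\tau(\lambda)})\,\eta,\qquad\text{where }\eta:=\xi_0/(1-\overline{\tau(0)}).
\end{equation}
Here $\eta$ is a measurable section over $\Omega^\perp$, which need not be square integrable. One may think of it as the height function applied to $\Omega$. Let $\nu$ be its spectral measure, so that $\|g(\tau)\eta\|^2=\int|g|^2d\nu$. It is a nonzero $\sigma$-finite measure on finite Blaschke products.

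\begin{proposition}\label{p4}
We have $V_sU(\lambda)V_s^*=U(\lambda+s)$ and $V_s\xi_0=\xi_s$.
\end{proposition}

\begin{proof}
By \eqref{half}, $U(\lambda)\mathcal K\subset\mathcal K$ and $U(\lambda)^{-1}\mathcal K'\subset\mathcal K'$. So for $\zeta\in\mathcal K$ and $\zeta'\in\mathcal K'$ the function $\langle V_{\bar z}\zeta',U(\lambda+z)V_z\zeta\rangle$ is real on $\partial\St$. It is therefore constant, which gives the first identity.

Clearly $\xi_s\in\mathcal K'$. The operator $N_s$ commutes with $\alpha_s(\A_{\le0})$, because $n_{\mathsf a}$ commutes with the sites. Hence $\alpha_s^{-1}(N_s)\in\A_{>0}$, and $U(s)\xi_s\in\mathcal K$.

For $z\in-\St$ put $\xi(z):=(1-\tau(z+i\pi))\eta$. Its boundary values are $\xi(s)=\xi_s$ and $\xi(s-i\pi)=-U(s)\xi_s$. The function $|1-\tau|^2$ is bounded and subharmonic, so it is at most the Poisson integral of its boundary values. Integrating against $\nu$, we get $\|\xi(z)\|\le1$. Thus $\xi(z)$ is weakly continuous in the closed strip and analytic inside. For $\zeta\in\mathcal K$ the function $\langle V_{\bar z}\zeta,\xi(z)\rangle$ is real on both boundary lines, hence constant. This gives the second identity.
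\end{proof}

By Proposition~\ref{p4} and \eqref{eta}, whenever $g(\tau)\eta\in\Hi$ we have
\begin{equation}\label{boost}
V_s\,g(\tau)\eta=g(\tau(\cdot+s))\,\eta .
\end{equation}
Also $V_sP_\pm V_s^*=e^{\mp s}P_\pm$. So $S$ and $V$ form a representation of the Poincar\'e group, and $\nu$ is invariant under shifts of the argument of $\tau$. Call $\tau$ \emph{centred} if $P_+=P_-$. Each $\tau$ is a shift of a unique centred one. Therefore
\begin{equation}\label{rho}
\int g\,d\nu=\int d\rho(\tau)\int_{\mathbb R}g(\tau(\cdot+\theta))\,d\theta
\end{equation}
for a nonzero measure $\rho$ on centred functions.

Let $J_j$ be the operator $-i\varkappa[h_j,n_j]$ minus its expectation. The continuity equation $i\varkappa\sum_k[h_k,n_0]=J_{-1}-J_0$ and \eqref{eta} give
\begin{equation}\label{J}
J_0\Omega=-iq(0)\eta .
\end{equation}
Since $J_0$ is local, $q(0)^k\eta\in\Hi$ for all $k\ge1$. Thus
\begin{equation}\label{moments}
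\int d\rho\int|1-\tau(\theta)|^2d\theta=\|\xi_0\|^2<\infty,\qquad\int d\rho\int q(\theta)^{2k}d\theta<\infty .
\end{equation}
By \eqref{q} we have $d\le C\int q^2d\theta$. So the degree $d$ is $\rho$-integrable, and $\rho$ is finite.

\subsection{The continuum limit (Theorems~\ref{t1} and~\ref{t2})}\label{ss5}

Let $\W:=\{y:y_1<0<y_2\}$ be the right wedge. Put $\M(y):=S(y)\M S(y)^*$. By \eqref{half} and \eqref{strong},
\begin{equation}\label{iso}
\M(y)\subset\M\qquad\text{for }y\in\overline\W .
\end{equation}
Put $\Lambda:=1+P_++P_-$, and let $\D$ be the common domain of its powers.

A \emph{smooth element} of $\M(y)$ is a finite sum of operators $\int k(y')S(y')BS(y')^*dy'$ with $B\in\M(y)$ and $k\in C_c^\infty(\W)$. Smooth elements of $\M(y)'$ are defined in the same way, with $-\W$ in place of $\W$. They preserve $\D$ and are weakly dense in the respective algebra.

\begin{lemma}\label{l3}
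The vectors $B\Omega$, with $B$ a smooth element of $\M(y)$, form a core for each power of $\Lambda$. The same holds for $\M(y)'$. Consequently, an operator on $\D$ bounded by a power of $\Lambda$ is zero if it kills $\Omega$ and commutes with the smooth elements of one of these algebras.
\end{lemma}

\begin{proof}
Let $\Psi$ be orthogonal to all the vectors $\Lambda^nB\Omega$. For $B_0\in\M(y)$, the tempered distribution $\langle\Psi,\Lambda^nS(y')B_0\Omega\rangle$ in $y'$ vanishes on $\W$. It is a boundary value of an analytic function, because $P_\pm\ge0$. So it vanishes identically, and $\Psi\perp B_0\Omega$. Hence $\Psi=0$. The other case is the same.
\end{proof}

\begin{lemma}[Energy bound]\label{l4}
For each finitely supported real sequence $g_j$ we have $\pm\sum g_jJ_j\le Q+C\sum g_j^2$.
\end{lemma}

\begin{proof}
First let $\sum g_j=0$, so that $g_j=b_{j+1}-b_j$ with finitely supported $b_j$. Put $Z:=\exp(i\sum b_jn_j)$. Then
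\[
\varkappa\sum(Z^*h_jZ-h_j)=\sum g_jJ_j+O\Bigl(\sum g_j^2\Bigr)
\]
in norm. The inequality $\langle ZA\Omega,QZA\Omega\rangle\ge0$, applied also with $-g$ in place of $g$, gives the bound on the core of local vectors. In general, extend $g$ by $r$ equal entries to make the sum zero, let $r\to\infty$, and use \eqref{erg}.
\end{proof}

We need the commutator theorem \cite[Theorem~X.36$'$]{RS}. Suppose that a symmetric form and its commutator with $\Lambda$ are both bounded by $C\Lambda$ as forms. Then the form defines an operator bounded by $C'\Lambda$, which is essentially self-adjoint on each core of $\Lambda$.

\begin{proposition}\label{p5}
There is a symmetric operator-valued tempered distribution $\Phi$ on $\D$, preserving $\D$ and covariant under $S$ and $V$, such that
\begin{equation}\label{vac}
\Phi(f)\Omega=-M^2\hat f(P_+,P_-)\,\eta .
\end{equation}
For real $f$, the operator $\Phi(f)$ is bounded by $C\Lambda$ and is essentially self-adjoint on each core of $\Lambda$. Its closure is affiliated with $\M(y)$ if $f\in C_c^\infty(y+\W)$, and with $\M(y)'$ if $f\in C_c^\infty(y-\W)$.
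\end{proposition}

\begin{proof}
For real $f\in C_c^\infty$ consider the bounded operators
\[
\Phi_\eps(f):=\sum_j\int\partial_2f(-j\eps,y_2)\;e^{iy_2P_-}V_\lambda J_jV_\lambda^*\,e^{-iy_2P_-}\,dy_2 .
\]
Conjugate Lemma~\ref{l4} by $V_\lambda$, and use $V_\lambda QV_\lambda^*=q(\lambda)\le C\eps P_+$. We get
\[
\pm\sum a_jV_\lambda J_jV_\lambda^*\le C\Lambda\qquad\text{whenever}\quad\eps\sum a_j^2\le1 .
\]
Applying this for each $y_2$ gives $\pm\Phi_\eps(f)\le|f|\,\Lambda$, where $|f|$ is a Schwartz norm independent of $\eps<1$. Choose a sequence $\eps\to0$ along which $\Lambda^{-1/2}\Phi_\eps(f)\Lambda^{-1/2}$ converges weakly for all $f$. Let $\Phi(f)$ be the limiting form, extended to Schwartz functions by continuity.

Conjugation of $\Phi_\eps(f)$ by $e^{iy_2P_-}$ shifts $f$ in $y_2$. Conjugation by $U(\lambda)^{-i}$ shifts $f$ by $i\eps$ in $y_1$. So $\Phi$ is translation covariant by \eqref{strong}, and $[\Lambda,\Phi(f)]=i\Phi(\partial_1f+\partial_2f)$. The commutator theorem now gives the operator bound and essential self-adjointness. Iterating the commutator shows that $\Phi(f)$ preserves $\D$.

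By \eqref{J} and \eqref{boost}, we have $V_\lambda J_jV_\lambda^*\Omega=-iq(\lambda)\tau(\lambda)^j\eta$. So by \eqref{asym} the sections $\Phi_\eps(f)\Omega$ converge pointwise to the right side of \eqref{vac}. The weak limit must agree with the pointwise one, which proves \eqref{vac}.

If $f\in C_c^\infty(\W)$, then only $j\ge1$ and $y_2>0$ contribute, and $\Phi_\eps(f)\in\M$ by \eqref{iso}. Hence $\Phi(f)$ commutes with the smooth elements of $\M'$, and its closure is affiliated with $\M$. The case of $-\W$ is the same, and general $y$ follows by covariance.

Finally, put $f_s(y):=f(e^sy_1,e^{-s}y_2)$. The operator $V_s\Phi(f)V_s^*-\Phi(f_s)$ kills $\Omega$ by \eqref{boost} and \eqref{vac}. For compactly supported $f$ it is zero by Lemma~\ref{l3}.
\end{proof}

Denote $\widetilde Y_\eps(f):=V_{-\lambda}Y_\eps(f)V_{-\lambda}^*$. Since $V_{-\lambda}$ fixes $\Omega$, the boosted fields have the same correlation functions as the original ones.

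\begin{lemma}\label{l5}
For each real $f\in C_c^\infty$ we have $\widetilde Y_\eps(f)\Omega\to\Phi(f)\Omega$ in norm as $\eps\searrow0$.
\end{lemma}

\begin{proof}
By \eqref{eta} and \eqref{boost}, we have $\widetilde Y_\eps(f)\Omega=g_\eps(\tau)\eta$, where
\[
g_\eps=(\overline{\tau(\lambda)}-1)(1-\overline{\tau(-\lambda)})\sum_{i,j}f(i\eps,j\eps)\,\tau(\lambda)^{-i}\tau(-\lambda)^j .
\]
By \eqref{asym}, $g_\eps\to g:=-M^2\hat f(P_+,P_-)$ pointwise. Put $\{r\}:=\min\{r,1/r\}$. Summation by parts gives
\[
|g_\eps|\le C\,\{|1-\tau(\lambda)|/\eps\}\,\{|1-\tau(-\lambda)|/\eps\}.
\]
Fix a centred $\tau$ and consider its shifts $\tau(\cdot+\theta)$. By \eqref{bounds}, $|g_\eps|\le CMe^{-|\theta|}$. So $\int|g_\eps-g|^2d\theta\to0$ for each $\tau$.

It remains to find a $\rho$-integrable bound for $\int|g_\eps|^2d\theta$; by Fatou's lemma it also bounds $\int|g|^2d\theta$. At a real point $\theta$, the $j$-th Blaschke factor differs by $O(e^{-|\theta-\theta_j|})$ from $1$ if $\theta_j\le\theta$, and from $e^{2i\varphi_j}$ otherwise. By the symmetry of the zeros, the product of these constants is $\pm1$. Therefore
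\[
|1-\tau(\theta)|\le Cq(\theta)\qquad\text{whenever }\re\tau(\theta)\ge0 .
\]
On this set, change the variable $\theta$ to $\arg\tau(\theta)$, which increases by $\pi d$ in total. On the complement use $\{r\}\le1\le|1-\tau|$. We obtain
\[
\int|g_\eps|^2d\theta\le C\int\{|1-\tau(\theta)|/\eps\}^2d\theta\le Cd\int_0^\infty\{r\}^2\frac{dr}r+C\int|1-\tau(\theta)|^2d\theta .
\]
The right side is $\rho$-integrable by \eqref{moments}. Apply \eqref{rho} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t1} and~\ref{t2}]
Take $y$ such that $f$ is supported in $y+\W$. Take integers $i_0,j_0$ with $(i_0\eps,j_0\eps)\to y$, and put $S_\eps:=U(\lambda)^{-i_0}U(-\lambda)^{j_0}$. By \eqref{half}, we have $Y_{i,j}\in\M$ for $i<0<j$. Hence $\widetilde Y_\eps(f)\in S_\eps\M S_\eps^*$ for small $\eps$.

Let $B$ be a smooth element of $\M'$. Put $B_\eps:=S_\eps BS_\eps^*$ and $B_0:=S(y)BS(y)^*$. Then $B_\eps\to B_0$ strongly by \eqref{strong}. By Lemma~\ref{l5},
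\[
\widetilde Y_\eps(f)B_\eps\Omega=B_\eps\widetilde Y_\eps(f)\Omega\to B_0\Phi(f)\Omega=\Phi(f)B_0\Omega .
\]
The vectors $B_0\Omega$ form a core for $\Phi(f)$ by Lemma~\ref{l3} and Proposition~\ref{p5}. So $\widetilde Y_\eps(f)\to\Phi(f)$ in the strong resolvent sense as $\eps\searrow0$. Consequently, $u(\widetilde Y_\eps(f))\to u(\Phi(f))$ strongly for each bounded continuous $u$ \cite[Theorem~VIII.20]{RS}. This and Lemma~\ref{l5} give both limits in Theorem~\ref{t1}.

Restrict everything to the closure of the vectors $\Phi(f_1)\cdots\Phi(f_n)\Omega$. Their span is Poincar\'e invariant, so it is a core for the restriction of $\Lambda$. By the commutator theorem $\Phi(f)$ is essentially self-adjoint on this span, and the closure of the span reduces $\Phi(f)$.

Two spacelike separated compact sets split into finitely many pieces, each pair of which lies in opposite wedges. So locality follows from Proposition~\ref{p5}. The spectrum condition, uniqueness of the vacuum, and Theorem~\ref{t2} follow from \eqref{gap}. The other axioms are contained in Proposition~\ref{p5}.
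\end{proof}

\subsection{Anomalous dimension (Theorem~\ref{t3})}\label{ss6}

\begin{proof}[Proof of Theorem~\ref{t3}]
By \eqref{vac} and \eqref{rho}, the required $\varrho$ is the distribution of $M$ under $\rho$.

We compute the norm of $Y_{0,0}\Omega$ in two ways. By \eqref{eta},
\[
I(\Theta):=\|Y_{0,0}\Omega\|^2=\int|1-\tau(\Theta)|^2\,|1-\tau(0)|^2\,d\nu .
\]
The right side is a bounded even function of $\Theta\in\mathbb R$. On the other hand, the identity
\[
(R^{-1}n_0R-n_0)^2=|\mathsf c|^2(n_{\mathsf a}-n_0)^2
\]
gives $I(\Theta)=|\mathsf c|^2\|(\alpha_0(N_\Theta)-n_0)\Omega\|^2$. The last norm is at most $1$. Its lower limit as $\Theta\to\infty$ is at least $\|\xi_0\|>0$, because $\xi_\Theta\to0$ weakly by \eqref{eta}. Thus $I(\Theta)$ is comparable to $e^{-2\gamma\Theta/\pi}$ for large $\Theta$.

For $0<a<2$ put $I_\pm(\tau):=\int e^{\pm a\theta}|1-\tau(\theta)|^2d\theta$. Then
\[
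\int I_+I_-\,d\rho=\int_{\mathbb R}e^{a\Theta}I(\Theta)\,d\Theta,
\]
and this is finite if and only if $a<2\gamma/\pi$. Let $\ell:=\max\theta_j-\min\theta_j$. By \eqref{unit} and \eqref{bounds},
\[
c\,e^{a\ell}\le I_+I_-\le CM^{2a}.
\]
The upper bound with $a=2\gamma/\pi$ shows that the moments of order $p\ge4\gamma/\pi$ are infinite.

The lower bound shows that $e^{a\ell}$ is $\rho$-integrable for $a<2\gamma/\pi$. Further, $\pi d=\int q\,d\theta\le C(1+\ell)\max q$ and $\max q^{2k}\le C\int q^{2k}d\theta$. So $d$ has finite moments of all orders, by \eqref{moments}. Since $M^2\le d^2e^\ell$, H\"older's inequality shows that the moments of $M$ of order $p<4\gamma/\pi$ are finite.
\end{proof}

\subsection{Non-Gaussianity (Theorem~\ref{t4})}\label{ss7}

The idea is that a Gaussian field would have a nonzero scalar commutator with a bounded operator built from $n_0$. We use Asgeirsson's lemma (see \cite{Bo61}): a smooth solution of the wave equation that vanishes with all its derivatives on a timelike segment vanishes in the double cone spanned by the segment.

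\begin{proof}[Proof of Theorem~\ref{t4}]
Assume the contrary. Then for real $f$, the distribution of $\Phi(f)$ in the state $\Omega$ is centred Gaussian. We work in the whole space $\Hi$.

\textbf{Step 1: the Fourier transform of $\Phi$ is supported in $\{p_+p_-\ge m_0^2\}$.} Let $f$ be a real Schwartz function with $\hat f$ vanishing on this set. Then $\Phi(f)\Omega=0$ by \eqref{vac}. Cut $f$ off smoothly to a function $f_r$ supported in $(-r,r)^2$, so that $\|\Phi(f_r)\Omega\|=O(r^{-2})$. Fix $a>0$, and let $E_r$ be the spectral projection of $\Phi(f_r)$ onto $\mathbb R\setminus[-a,a]$. The Gaussian tail bound gives $\|E_r\Omega\|\le Ce^{-cr^4}$.

Take $B\in\M'$ with $\|B\|\le1$. The vector $E_rS(y)B\Omega$ is analytic and bounded by $1$ for $\im y_1,\im y_2>0$. For real $y_1\ge r$ and $y_2\le-r$, its norm is at most $\|E_r\Omega\|$, because $E_r\in\M(y)$. The product harmonic measure of this quadrant, seen from $(i,i)$, is at least $cr^{-2}$. By subharmonicity,
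\[
\|E_r\,e^{-P_+-P_-}B\Omega\|\le Ce^{-cr^2}.
\]
So $E_r\to0$ strongly for each $a$. Since $\Phi(f_r)\to\Phi(f)$ on the common core $\D$, we get $\Phi(f)=0$.

\textbf{Step 2: a bounded field and mass slices.} Put
\[
\Xi(f):=\int\partial_1\partial_2f(y)\,S(y)n_0S(y)^*\,dy .
\]
This is a bounded operator preserving $\D$. It lies in $\M(y)'$ for $f\in C_c^\infty(y-\W)$. By \eqref{eta} and \eqref{vac}, $\Xi(f)\Omega=(1-\overline{\tau(0)})\Phi(f)\Omega$. By Lemma~\ref{l3},
\[
\Xi(f)=\Phi(f)-U(0)^{-1}\Phi(f)U(0).
\]
So Step 1 applies to $\Xi$ as well.

Take a real $\chi\in C_c^\infty(0,\infty)$ supported in an interval of length less than $m_0$, such that $\int\chi^2d\varrho>0$. Let $\Phi_\chi$ and $\Xi_\chi$ be the fields obtained by multiplying $\hat f$ by $\chi(\sqrt{p_+p_-})$, and by zero for $p_+p_-\le0$. We claim that they are affiliated with the same wedge algebras as $\Phi$ and $\Xi$.

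Indeed, let $u(y)$ be a matrix element between vectors of $\D$ of the commutator of $\Phi(y)$ or $\Xi(y)$ with a smooth element of the opposite algebra. It vanishes in a wedge. After smearing with a test function of small support, we may assume that $u$ is smooth. Multiply its Fourier transform by $\cos(r\sqrt{p_+p_-})$, which is legitimate by Step 1. This gives a solution $u(y,r)$ of the wave equation in $2+1$ dimensions.

All derivatives of this solution vanish for $r=0$ and $y$ in the wedge. The double cones of the timelike segments in the wedge cover the product of the wedge with the $r$-axis. So by Asgeirsson's lemma $u(y,r)=0$ for all $y$ in the wedge and all $r$. Integrating against the cosine transform of $\chi$ proves the claim.

\textbf{Step 3: the commutator is a scalar.} Fix $g\in C_c^\infty$ and $\Psi\in\D$ with $\Psi\perp\Omega$. By Step 2, the distribution
\[
f\mapsto\langle\Psi,[\Phi_\chi(f),\Xi_\chi(g)]\Omega\rangle
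\]
vanishes in a right wedge. Its Fourier transform is supported in the union of the forward and backward cones.

If $\hat f$ is supported in the backward cone, then $\Phi_\chi(f)\Omega=0$. In this case the vector $\Phi_\chi(f)\Xi_\chi(g)\Omega$ has momenta of the form $p'-p$, where $p,p'$ lie in the forward cone and have masses $M,M'\in\operatorname{supp}\chi$. Since $(p'-p)^2\le(M'-M)^2<m_0^2$, this vector is a multiple of $\Omega$ by \eqref{gap}.

So only the forward cone contributes, and the distribution is a boundary value of an analytic function. As it vanishes on an open set, it vanishes identically. Thus $[\Phi_\chi(f),\Xi_\chi(g)]\Omega=\kappa\,\Omega$ for a number $\kappa=\kappa(f,g)$. For $f\in C_c^\infty$, Step 2 and Lemma~\ref{l3} give $[\Phi_\chi(f),\Xi_\chi(g)]=\kappa$ on $\D$.

\textbf{Step 4: contradiction.} For real $f\in C_c^\infty$ we obtain
\[
e^{is\Phi_\chi(f)}\,\Xi_\chi(g)\,e^{-is\Phi_\chi(f)}=\Xi_\chi(g)+is\kappa .
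\]
The left side is bounded uniformly in $s$, so $\kappa=0$. By linearity and continuity, $\kappa(f,g)=0$ for all Schwartz functions. Take $f=\bar g$, with $\hat g$ supported in the forward cone. Then
\[
0=\kappa(\bar g,g)=\int(1-\overline{\tau(0)})\,\chi(M)^2M^4\,|\hat g(P_+,P_-)|^2\,d\nu .
\]
But $\re(1-\overline{\tau(0)})>0$ almost everywhere with respect to $\nu$. So the real part of the integral is positive for a suitable $g$, a contradiction.
\end{proof}

\end{document}
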